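\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,enumitem,hyperref}
\setenumerate[1]{label={\upshape(\arabic*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremi}{Theorem}
\renewcommand{\thetheoremi}{\Alph{theoremi}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\Kb}{\overline{\mathsf{K}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\yo}{\mathbf{y}}
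\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\md}{\mathsf{mod}}
\DeclareMathOperator{\Ab}{\mathsf{Ab}}
\DeclareMathOperator{\Iso}{\mathsf{Iso}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Img}{Im}
\DeclareMathOperator{\val}{val}

\begin{document}
\title[The inverse problem for Grothendieck monoids]{The inverse problem for Grothendieck monoids and $\K_0$ of unit-regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study which commutative monoids occur as Grothendieck monoids. First, we show that every commutative monoid comes from an extriangulated category. Second, we show that a countable cancellative monoid comes from an abelian category if and only if it is a reduced refinement monoid, and that the category can be chosen so that all short exact sequences split. Consequently, the ordered Grothendieck groups of countable unit-regular rings are exactly the countable Riesz groups with order unit. This solves the cancellative case of the realization problem for von Neumann regular rings, with no assumption on perforation, torsion, divisibility or ideals.
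\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\cC$ be a skeletally small extriangulated category \cite{NP}. Its \emph{Grothendieck monoid} $\M(\cC)$ is generated by the isomorphism classes of objects, subject to $[0]=0$ and to $[Y]=[X]+[Z]$ for each conflation $X\to Y\to Z$. Enomoto and Saito \cite{ES} used it to classify subcategories and to study localizations, and they asked whether every commutative monoid has this form \cite[Section 6.1]{ES}. This paper is about that inverse problem. For extriangulated categories it has a short solution.

\begin{theoremi}[= Theorem \ref{thm:extri}]\label{thm:A}
Every commutative monoid is the Grothendieck monoid of an extension-closed subcategory of a triangulated category.
\end{theoremi}

The problem is much harder for an abelian category $\cA$. Here $\M(\cA)$ is \emph{reduced} (its only unit is $0$) and has \emph{refinement}: if $a_1+a_2=b_1+b_2$, then $a_i=c_{i1}+c_{i2}$ and $b_j=c_{1j}+c_{2j}$ for some $c_{ij}$. Call $\cA$ \emph{split} if all its short exact sequences split. The finitely generated projective modules over a von Neumann regular ring $R$ form such a category, whose Grothendieck monoid is denoted by $V(R)$. The \emph{realization problem}, which goes back to Goodearl \cite{Go3}, asks whether every countable reduced refinement monoid is of the form $V(R)$; see \cite{Ara}. A bound on the cardinality is necessary, since Wehrung \cite{We2} found cancellative counterexamples of size $\aleph_2$. Our main result settles the problem for all cancellative monoids.

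\begin{theoremi}[= Theorem \ref{thm:main}]\label{thm:B}
Let $k$ be a finite or countable field. The following are equivalent for a countable cancellative monoid $M$.
\begin{enumerate}
\item $M$ is a reduced refinement monoid.
\item $M\cong\M(\cA)$ for an abelian category $\cA$.
\item $M\cong\M(\cA)$ for a countable $k$-linear split abelian category $\cA$.
\end{enumerate}
\end{theoremi}

The monoids in (1) are the positive cones of countable \emph{Riesz groups}, that is, of directed partially ordered abelian groups with the interpolation property. A regular ring $R$ is unit-regular exactly when $V(R)$ is cancellative. Thus we obtain the range of $\K_0$ on countable unit-regular rings.

\begin{theoremi}[= Corollary \ref{cor:ring}]\label{thm:C}
Let $k$ be a finite or countable field, and let $G$ be a countable partially ordered abelian group with an order unit $u$. Then $(G,u)\cong(\K_0(R),[R])$ for some unit-regular $k$-algebra $R$ if and only if $G$ is a Riesz group.
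\end{theoremi}

For unperforated $G$ this is the classical theorem of Elliott \cite{Ell} and Effros--Handelman--Shen \cite{EHS}, and $R$ can be taken to be a direct limit of semisimple algebras. Such limits give no other groups. Goodearl \cite{Go4} constructed unit-regular rings with torsion in $\K_0$, and perforated Riesz groups exist even among the simple groups of rank one \cite{OPP}. In other directions, the realization problem has been solved for purely infinite simple monoids \cite{AGP}, for some wild monoids \cite{AG2}, for finitely generated monoids \cite{ABP}, and for super adaptable monoids \cite{ABCPV}. The monoids in the last two classes are unperforated.

We construct the category in Theorem \ref{thm:B} as a direct limit, assigning values in $G$ to more and more objects. There are three ingredients.
\begin{itemize}
\item Freely splitting an exact sequence, or freely adjoining an isomorphism between two objects of the same class, creates no new inequality in the Grothendieck group (Theorem \ref{thm:core}).
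\item Each approximation is mapped to a category generated by finitely many free isomorphisms. There any given object can be assigned a value, at the cost of replacing $G^+$ by a larger cone (Theorem \ref{thm:refine}). This step deals with torsion and with subquotients of $G$ isomorphic to $\Z$.
\item The values are moved back into $G^+$ by a small correction, found by repeated halving (Propositions \ref{prop:measure} and \ref{prop:correct}). This step deals with perforation.
\end{itemize}
The categories of free isomorphisms are Bergman's \cite{Ber}. The functions $\chi_W$ in Section \ref{sec:3} are modelled on the description of generic ranks in \cite{Sch,CB}. We also adapt an argument of Bongartz \cite{Bon}, and Proposition \ref{prop:shen} is an approximate form of the main lemma of \cite{EHS}, in the spirit of \cite{GH}.

\medskip\noindent
{\bf Organization.}
Section \ref{sec:2} proves Theorem \ref{thm:A} and recalls the necessary condition in Theorem \ref{thm:B}. Sections \ref{sec:3} and \ref{sec:4} supply the first two ingredients, and Section \ref{sec:5} proves Theorems \ref{thm:B} and \ref{thm:C}. Section \ref{sec:6} lists what remains open. The results on Riesz groups are proved in Appendix \ref{app}, which is independent of the rest.

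\medskip\noindent
{\bf Conventions.}
Monoids are commutative, $0\in\N$, and finite sets are countable. From Section \ref{sec:3} on, $k$ is a countable field and $\md k$ is the category of finite-dimensional vector spaces. Categories and functors are then $k$-linear, and each category is equivalent to one with countably many morphisms.

\section{Grothendieck monoids of extriangulated and abelian categories}\label{sec:2}
In this section, we solve the inverse problem for extriangulated categories and explain the restriction in the abelian case.

\begin{theorem}\label{thm:extri}
For every monoid $M$ there is an extension-closed subcategory $\cC$ of a skeletally small triangulated category with $\M(\cC)\cong M$.
\end{theorem}
\begin{proof}
Adjoin a new zero to $M$. This gives a reduced monoid $M'$ and a homomorphism $M'\to M$ which is the identity on $M$. Every reduced monoid is the monoid $\Iso\cP$ of isomorphism classes of an additive category $\cP$ (see \cite{Ber,BD}, and \cite[Section 4]{AG1} for the case without order unit). Take such a $\cP$ for $M'$, and let $P_m$ correspond to $m\in M$.

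Let $\cC\subseteq\K^{\mathrm b}(\cP)$ consist of the objects isomorphic to a complex $X=(P_0^n\to X^0)$ in degrees $-1,0$. An extension of two such complexes is represented by a complex whose terms are the direct sums of their terms, so $\cC$ is extension-closed. A homotopy equivalence $X\simeq Y$ has a contractible cone, which gives $X^0\oplus Y^{-1}\cong Y^0\oplus X^{-1}$. Hence sending $X$ to the image of $[X^0]$ in $M$ defines a homomorphism $\M(\cC)\to M$.

The conflation $P_0\to0\to P_0[1]$ and the isomorphism $P_0\oplus P_0\cong P_0$ give $[P_0]=[P_0[1]]=0$. The conflation $X^0\to X\to P_0^n[1]$ then gives $[X]=[X^0]$. Thus $m\mapsto[P_m]$ is an inverse.
\end{proof}

The next fact is well known; compare \cite{Bro}.

\begin{proposition}\label{prop:necessary}
The Grothendieck monoid of an abelian category is a reduced refinement monoid.
\end{proposition}
\begin{proof}
By the Schreier refinement theorem, $[X]=[Y]$ holds if and only if $X$ and $Y$ have finite filtrations with the same nonzero factors up to order. In particular the monoid is reduced. If $[X_1\oplus X_2]=[Y_1\oplus Y_2]$, we may refine such filtrations so that they pass through $X_1$ and $Y_1$. Sorting the factors accordingly gives a refinement.
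\end{proof}

\section{Adjoining a common complement}\label{sec:3}
In this section, we study an operation on an abelian category $\cA$ which can split a sequence or make two objects isomorphic.

\subsection{Dimensions and points}
\begin{definition}
A \emph{dimension} on $\cA$ is a homomorphism $\delta\colon\K_0(\cA)\to\Gamma$ to an abelian group. We put $\Gamma^+=\{\delta F\mid F\in\cA\}$ and preorder $\Gamma$ by this cone.
\begin{enumerate}
\item $\delta$ is \emph{strict} if $\Gamma^+\cap-\Gamma^+=0$. Then the \emph{null objects}, those with $\delta F=0$, form a Serre subcategory.
\item A \emph{point} is a homomorphism $\varphi\colon\Gamma\to\Z$ such that $\varphi\delta=\dim\Phi$ for an exact functor $\Phi\colon\cA\to\md k$. We say that $\Phi$ \emph{belongs to} $\varphi$.
\item $\delta$ is \emph{residually finite} if each non-torsion element of $\Gamma$ is nonzero at some point, and $\Gamma^+$ contains no nonzero torsion element.
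\end{enumerate}
\end{definition}

Points are closed under sums and are nonnegative on $\Gamma^+$. In particular, a residually finite dimension is strict. For a finitely generated subgroup $\Lambda\subseteq\Gamma$, let $C(\Lambda)\subseteq\Hom(\Lambda,\Q)$ be the convex cone of nonnegative rational multiples of restrictions of points.

\begin{lemma}\label{lem:cone}
Let $\delta$ be residually finite, and let $\omega$ lie in the interior of $C(\Lambda)$.
\begin{enumerate}
\item If $\Lambda\subseteq\Lambda'\subseteq\Gamma$ and $\Lambda'$ is finitely generated, then $\omega$ extends to an interior element of $C(\Lambda')$.
\item If $\theta\in\Lambda$ and $\omega(\theta)=0$, then the induced dimension with values in $\Gamma/\Z\theta$ is residually finite, and $\omega$ is interior in $C(\Lambda/\Z\theta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\psi$ be the sum of finitely many points whose restrictions span $\Hom(\Lambda',\Q)$. For small $\eps>0$ we have $\omega-\eps\psi|_\Lambda=\psi_0|_\Lambda$ for a nonnegative multiple $\psi_0$ of a point. Take the restriction of $\psi_0+\eps\psi$.

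(2) The second assertion follows from $C(\Lambda/\Z\theta)=C(\Lambda)\cap\theta^\perp$. The first is clear if $\theta$ is torsion. Otherwise there are positive multiples $\varphi_\pm$ of points with $\varphi_\pm(\theta)=\pm1$. Let $\gamma$ be killed by all points which kill $\theta$. Then $\varphi_+(\gamma)+\varphi_-(\gamma)=0$. Adding a multiple of $\varphi_+$ or $\varphi_-$ to an arbitrary point $\varphi$, we find $\varphi(\gamma)=\varphi_+(\gamma)\varphi(\theta)$. Hence $\gamma=\varphi_+(\gamma)\theta$ in $\Gamma\otimes\Q$, so $\gamma$ is torsion modulo $\theta$. If also $\gamma\in\Gamma^+$, then $\varphi_\pm(\gamma)=0$, so $\gamma$ is torsion and hence zero.
\end{proof}

\subsection{The universal construction}
Fix subobjects $A,B$ of an object $E\in\cA$ such that \emph{either $A=B$ or $A\cap B=0$}. A \emph{common complement} for an exact functor $\Phi\colon\cA\to\cB$ is a subobject $Y\subseteq\Phi E$ with $\Phi E=Y\oplus\Phi A=Y\oplus\Phi B$.

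\begin{theorem}\label{thm:core}
There are an abelian category $\cA'$ and an exact functor $\cA\to\cA'$ with a common complement $X$, such that each pair $(\Phi,Y)$ as above extends to an exact functor $\Phi_Y\colon\cA'\to\cB$ sending $X$ to $Y$. Each residually finite dimension $\delta\colon\K_0(\cA)\to\Gamma$ with $\delta A=\delta B$ extends to a dimension $\delta'$ on $\cA'$, with values in a group $\Gamma'\supseteq\Gamma$, such that the following hold.
\begin{enumerate}
\item $\Gamma'^+\cap\Gamma=\Gamma^+$.
\item $\Gamma'/\Gamma$ is free and $\delta'$ is residually finite.
\item Let $\eps\colon\K_0(\cB)\to\Delta$ be strict, and let $\pi\colon\Gamma\to\Delta$ satisfy $\pi\delta=\eps\Phi$. Then $\pi$ extends to $\pi'\colon\Gamma'\to\Delta$ with $\pi'\delta'=\eps\Phi_Y$. In particular, every point of $\delta$ extends to a point of $\delta'$.
\item A homomorphism $\Gamma_1\to\Gamma_2$ commuting with two such dimensions extends to a homomorphism $\Gamma'_1\to\Gamma'_2$ commuting with their extensions.
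\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. The letter $C$ stands for either $A$ or $B$.

Let $\cC$ be the abelian category of morphisms $u\colon U\to E\otimes V$ with $U\in\cA$ and $V\in\md k$. We write $(V,U)$ when $u$ is understood. Let $\yo\colon\cC\to\md\cC$ be the Yoneda embedding into the abelian category of finitely presented functors. Each object of $\md\cC$ has a projective resolution given by an exact sequence
\begin{equation}\label{eq:lex}
0\to W_1\to W_2\to W_3
\end{equation}
in $\cC$ \cite{Aus}. Hence $\K_0(\md\cC)$ is the split Grothendieck group of $\cC$, and left exact functors on $\cC$ extend to exact functors on $\md\cC$.

Define $\cA'$ as the quotient of $\md\cC$ by the Serre subcategory generated by the following objects:
\begin{itemize}
\item the cokernel of $\yo(0,U)\to\yo(0,U')$, for each epimorphism $U\to U'$;
\item the kernel $\yo(k,0)$ of $\yo(k,E)\to\yo(0,E)$;
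\item the kernel $\yo(k,C)$ and the cokernel of $\yo(k,E)\to\yo(0,E/C)$.
\end{itemize}
Then $U\mapsto\yo(0,U)$ is exact, with the common complement $X=\yo(k,E)$. Given $(\Phi,Y)$, the left exact functor $(V,U)\mapsto\Ker(\Phi U\to(\Phi E/Y)\otimes V)$ extends to $\md\cC$ and kills the listed objects. This defines $\Phi_Y$.

Next we construct $\Gamma'$. Let $\overline\cA$ be the quotient of $\cA$ by the null objects. Let $\cS$ be the category of pairs $W=(V,U)$ with $U\subseteq E\otimes V$ in $\overline\cA$, whose morphisms are the linear maps $g$ with $(1\otimes g)U\subseteq U'$. It is Hom-finite and has kernels and cokernels, so it is Krull--Schmidt. For a subspace $L\subseteq V$, put
\[
W|L=(L,\,U\cap(E\otimes L)),\qquad \chi_W(L)=\delta(U\cap(E\otimes L))-(\dim L)\,\delta A,
\]
and let $W/L$ be $V/L$ with the image of $U$. Let $\Gamma'$ be the group completion of the monoid $\Gamma\times\Iso\cS$ modulo the relations
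\begin{align}
W&=\chi_W(L_0)+W/L_0 &&\text{if } C\otimes L_0\subseteq U,\tag{R1}\\
W&=W|L_0 &&\text{if } U\subseteq E\otimes L_0+C\otimes V.\tag{R2}
\end{align}
For $W=(u\colon U\to E\otimes V)$ in $\cC$, put $h(W)=\delta(\Ker u)+(V,\Img u)\in\Gamma\times\Iso\cS$. Setting $\delta'(\yo W)=h(W)$ defines a dimension on $\md\cC$. We will see at the end that it descends to $\cA'$.

Assertion (4) is clear from this presentation. For (3), we may divide $\cB$ by its null objects and put $\pi'(V,U)=\eps(\Phi U\cap(Y\otimes V))$. The snake lemma shows that this respects the relations. Indeed, the map $\Phi U\to(\Phi E/Y)\otimes V$ is surjective for $W|L_0$ in (R1), and injective for $W/L_0$ in (R2). The claim on points follows because two subspaces of equal dimension in a finite-dimensional space have a common complement.

\subsection{No new inequalities}
\begin{lemma}\label{lem:fixed}
If the image of $\ell\in\Gamma$ lies in $\Gamma'^+$, then $\ell\in\Gamma^+$. In particular, $\Gamma\to\Gamma'$ is injective.
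\end{lemma}
\begin{proof}
In $\Gamma\times\Iso\cS$, write $\ell+W\sqsubseteq\ell'+W'$ if there is an inclusion-preserving map $f$ from the subspaces of $V$ to those of $V'$ such that
\[
\ell+\chi_W(L)\le\ell'+\chi_{W'}(f(L))\quad\text{for all }L.
\]
For a sequence \eqref{eq:lex} and $L\subseteq V_2$ with image $\overline L\subseteq V_3$, the sequence
\[
0\to u_1^{-1}(E\otimes(L\cap V_1))\to u_2^{-1}(E\otimes L)\to u_3^{-1}(E\otimes\overline L)
\]
is exact. Thus $L\mapsto(L\cap V_1)\oplus\overline L$ shows that $h(W_2)\sqsubseteq h(W_1)+h(W_3)$. Applying this to split sequences, we see that the preorder $\sqsubseteq$ is compatible with addition.

Both (R1) and (R2) hold with $\sqsubseteq$ in either direction. For (R1), write $L+L_0=L\oplus L_1$ with $L_1\subseteq L_0$. Since $C\otimes L_1\subseteq U$, we have
\[
\chi_W(L)\le\chi_W(L+L_0)=\chi_W(L_0)+\chi_{W/L_0}((L+L_0)/L_0).
\]
So we can use images and preimages under $V\to V/L_0$. For (R2), the quotient of $U\cap(E\otimes L)$ by $U\cap(E\otimes(L\cap L_0))$ embeds in $C\otimes(L/(L\cap L_0))$. Hence $\chi_W(L)\le\chi_W(L\cap L_0)$, and we can use intersection with $L_0$ and inclusion.

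Now suppose that $\ell=h(W_1)-h(W_2)+h(W_3)$ in $\Gamma'$. By the above, there is $z\in\Gamma\times\Iso\cS$ with
\[
h(W_2)+z\sqsubseteq h(W_1)+h(W_3)+z\sqsubseteq\ell+h(W_2)+z.
\]
Therefore $W\sqsubseteq\ell+W$ for some $W\in\cS$, say by a map $f$. The chain $0\subseteq f(0)\subseteq f^2(0)\subseteq\cdots$ stops at a fixed point $L$, and $\chi_W(L)\le\ell+\chi_W(L)$ gives $\ell\ge0$. Injectivity follows from strictness.
\end{proof}

\subsection{Separation by points}
Call $W\in\cS$ \emph{minimal} if $\Hom((k,C),W)=0=\Hom(W,(k,C))$ for $C=A,B$. Minimal objects are closed under sums and summands. If $W$ is not minimal, then (R1) applies to a line or (R2) applies to a hyperplane. By induction on $\dim V$, the indecomposable minimal objects generate $\Gamma'/\Gamma$.

\begin{lemma}\label{lem:separate}
Let $W_1,W_2$ be minimal, and let $T\in\cS$ satisfy $\Hom(T,(k,C))=0$ for $C=A,B$. Then there are points $\varphi,\varphi'$ of $\delta'$ which agree on $\Gamma$ and satisfy $(\varphi-\varphi')(W_j)=\dim\Hom(T,W_j)$ for $j=1,2$.
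\end{lemma}
\begin{proof}
Put $W=W_1\oplus W_2=(V,U)$ and $T=(V_T,U_T)$. We may assume $V\ne0$.

The functors belonging to points of $\delta$ are jointly faithful on $\overline\cA$ and closed under sums. So, given a finite-dimensional space of morphisms $F\to F'$, there are such a functor $\Phi$ and a vector of $\Phi F$ killed by none of its nonzero members. We apply this to the morphisms $C\to(E\otimes V)/U$, $U_T\to(E\otimes V)/U$ and $U_T\to E/C$ induced by $V$, $\Hom_k(V_T,V)$ and $V_T^*$. We obtain $\Phi$, vectors $\xi_C\in\Phi C$, and $\sum\eta_i\otimes v_i\in\Phi U_T$ for a basis $(v_i)$ of $V_T$, with the following properties:
\begin{itemize}
\item $\xi_C\otimes v\notin\Phi U$ for $0\ne v\in V$;
\item the $\eta_i$ are linearly independent modulo $\Phi C$;
\item their span $Z_0$ satisfies $\Phi U\cap(Z_0\otimes V)\cong\Hom(T,W)$.
\end{itemize}

Write $F^\infty$ for the direct sum of countably many copies of $\Phi F$, and $F^{(n)}$ for the sum of the first $n$. Place $Z_0$ in the first copy. Call $y\in E^\infty$ \emph{fresh} over a subspace $Z$ if, in some copy, $y$ has component $\xi_A$ or $\xi_B$ while $Z$ has component zero. In this case
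\begin{equation}\label{eq:fresh}
z\in Z\otimes V,\quad z+y\otimes v\in U^\infty\quad\Longrightarrow\quad v=0.
\end{equation}
Let $a_i,b_i$ be the vectors $\xi_A,\xi_B$ placed in distinct new copies. If $A=B$, let $Z=Z_0$, and let $Z'$ be spanned by the $\eta_i+a_i$. If $A\cap B=0$, let $Z$ be spanned by the $\eta_i$ and $\eta_i+a_i+b_i$, and $Z'$ by the $\eta_i+a_i$ and $\eta_i+b_i$. In both cases $Z\oplus C^\infty=Z'\oplus C^\infty$, and \eqref{eq:fresh} gives
\begin{equation}\label{eq:ZZ}
U^\infty\cap(Z\otimes V)\cong\Hom(T,W),\qquad U^\infty\cap(Z'\otimes V)=0.
\end{equation}

Enumerate the pairs $(e,C)$, where $e$ runs through a basis of $E^\infty$. For each pair choose a vector of $e+C^\infty$ which is fresh over $Z+Z'$ and the earlier choices. The span $N$ of these vectors satisfies $N+C^\infty=E^\infty$. By \eqref{eq:fresh}, the intersection of $(Z+Z')\otimes V$ with $U^\infty+N\otimes V$ lies in $U^\infty$. Hence there is a linear map $\lambda$ of finite rank on $E^\infty\otimes V$ which kills $U^\infty+N\otimes V$, and whose kernel on $(Z+Z')\otimes V$ lies in $U^\infty$.

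The space $N_1=\{e\mid\lambda(e\otimes V)=0\}$ contains $N$ and has finite codimension. So for large $n$ we have $Z+Z'\subseteq E^{(n)}$, and $N_2=N_1\cap E^{(n)}$ satisfies $N_2+C^{(n)}=E^{(n)}$. The two spaces $N_2\cap(Z+C^{(n)})$ have equal dimension; let $N_3$ be a common complement to them in $N_2$. Then $Z\oplus N_3$ and $Z'\oplus N_3$ are common complements for $\Phi^{\oplus n}$. The choice of $\lambda$ gives
\[
U^{(n)}\cap((Z\oplus N_3)\otimes V)=\bigl(U^{(n)}\cap(Z\otimes V)\bigr)\oplus\bigl(U^{(n)}\cap(N_3\otimes V)\bigr),
\]
and similarly for $Z'$. This and \eqref{eq:ZZ} are compatible with $W=W_1\oplus W_2$, so the two associated points have the required difference.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:core}]
Let $W_1,W_2$ be minimal, with no common nonzero summand and with $W_1\ne0$. We claim that $\dim\Hom(T,W_1)\ne\dim\Hom(T,W_2)$ for some $T$ as in Lemma \ref{lem:separate}. Suppose not, and argue as in \cite{Bon}. A basis of $\Hom(W_1,W_2)$ gives a morphism $W_1\to W_2^n$; let $T$ be its cokernel. The hypothesis applies to $T$, $W_2^n$ and $W_1$. In the exact sequence
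\[
0\to\Hom(T,-)\to\Hom(W_2^n,-)\to\Hom(W_1,-),
\]
the last map is surjective at $W_2$, hence at $W_1$ by counting dimensions. Then $W_1$ is a summand of $W_2^n$, a contradiction.

By Lemma \ref{lem:separate}, the indecomposable minimal objects therefore form a basis of $\Gamma'/\Gamma$, and every element outside $\Gamma$ is nonzero at some point. The same holds for non-torsion elements of $\Gamma$, since points extend. A torsion element of $\Gamma'^+$ lies in $\Gamma^+$ by Lemma \ref{lem:fixed}, so it is zero. Thus $\delta'$ is residually finite on $\md\cC$.

Finally, (R2) gives $(k,0)=(k,C)=0$ and (R1) gives $(k,E)=\delta(E/C)$. So the objects listed in the definition of $\cA'$ are null, and $\delta'$ and its points descend to $\cA'$.
\end{proof}

\section{Categories of free isomorphisms}\label{sec:4}
In this section, we fix a Riesz group $G$. We use the notation $\preceq$, $\gen{x}$ and $G^\sharp$ of Appendix \ref{app}.

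\subsection{Frames}
A \emph{frame} $H$ is the additive $k$-linear category freely generated by objects $e_1,\dots,e_n$, called \emph{vertices}, and finitely many isomorphisms $x_r\colon A_r\to B_r$ between direct sums of vertices. We identify its objects with elements of $\N^n$, and put $\K(H)=\Z^n/\sum_r\Z(A_r-B_r)$. A \emph{weight} is a homomorphism $d\colon\K(H)\to G$ with $d(e_i)\in G^\sharp$ for all $i$.

For $t\in\N^n$ and $w\in\Z^n$ put $t(w)=\sum t_iw_i$. Call $t$ a \emph{solution} if $t(A_r)=t(B_r)$ for all $r$. The solutions are the dimension vectors of functors $H\to\md k$. A \emph{face} is the support of a solution. Faces are closed under unions, so there is a largest one. For a face $\sigma$, let $H_\sigma$ be the frame obtained by setting $e_i=0$ for $i\notin\sigma$.

We use Stiemke's theorem of the alternative in the following form: if a set $\sigma$ is not a face, then some integer combination $\theta^\sigma$ of the $A_r-B_r$ has coordinates in $\sigma$ which are nonnegative and not all zero. Since $d(\theta^\sigma)=0$, it follows that
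\[
\sigma(I)=\{i\mid d(e_i)\notin I\}
\]
is a face for every weight $d$ and every ideal $I$. The weight then induces a map $\K(H_{\sigma(I)})\to G/I$.

Let $\Ab(H)$ be the free abelian category on $H$ \cite{Fre}. Functors from $H$ to abelian categories extend to exact functors on $\Ab(H)$, uniquely up to isomorphism. Moreover, $H$ is a full subcategory consisting of projective objects, and each object of $\Ab(H)$ is the kernel of a map between cokernels of morphisms of $H$. Let $\Kb(H)$ be the quotient of $\Gamma=\K_0(\Ab(H))$ by $\Gamma^+\cap-\Gamma^+$. It carries the universal strict dimension on $\Ab(H)$.

\begin{proposition}\label{prop:frame}
For a face $\sigma$, this dimension on $\Ab(H_\sigma)$ is residually finite. The map $\K(H_\sigma)\to\Kb(H_\sigma)$ is injective with free cokernel, and $\K(H_\sigma)\cap\Kb(H_\sigma)^+$ is the image of $\N^\sigma$. Each solution with support $\sigma$ is interior in $C(\K(H_\sigma))$.
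\end{proposition}
\begin{proof}
The last assertion holds because every solution extends to a point. For the others, assume $H=H_\sigma$ and use induction on the number of isomorphisms. If there are none, then $\Ab(H)=(\md k)^n$.

Let $H$ arise from $H_0$ by adjoining $x\colon A\to B$. By Lemma \ref{lem:cone} (2), Theorem \ref{thm:core} applies to $\cA=\Ab(H_0)$, $E=A\oplus B$ and $\Gamma=\Kb(H_0)/\Z(A-B)$. Common complements are graphs of isomorphisms. So the universal properties give exact functors $\Ab(H)\to\cA'\to\Ab(H)$ whose composite is isomorphic to the identity. By Theorem \ref{thm:core} (3), they exhibit $\Kb(H)$ as a retract of $\Gamma'$, compatibly with $\K(H)$. The assertions follow from Theorem \ref{thm:core} (1) and (2).
\end{proof}

\subsection{Pencils and isolators}
Call a morphism of a frame \emph{constant} if it is a matrix of scalar multiples of identities of vertices. The constant morphisms form a semisimple abelian category. A \emph{pencil} consists of $V\in\md k$ and a constant subobject $R\subseteq\bigoplus_r(A_r\oplus B_r)\otimes V$. It defines a morphism
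\[
f_R\colon R\to\bigoplus_rB_r\otimes V,\qquad(a,b)\mapsto b-xa,\qquad\text{where }x=\bigoplus_r x_r\otimes1_V.
\]
Say that $f$ \emph{reduces} to $f'$ if the direct sum of $f$ and an isomorphism is isomorphic to the direct sum of $f'$ and a constant morphism. For example, a morphism into $Y\oplus Y'$ whose first component $g$ is constant reduces to the restriction of its second component to $\Ker g$.

\begin{lemma}\label{lem:pencil}
Every morphism $f$ of $H$ reduces to $f_R$ for some pencil.
\end{lemma}
\begin{proof}
We use Higman's linearization: $g+h_1h_2$ reduces to $\left[\begin{smallmatrix}g&h_1\\-h_2&1\end{smallmatrix}\right]$, and $g+h_1x_r^{-1}h_2$ reduces to $\left[\begin{smallmatrix}g&h_1\\-h_2&x_r\end{smallmatrix}\right]$. Thus we may assume $f=f_0+pxq$ with $f_0,p,q$ constant. This reduces to $(\xi,b)\mapsto(f_0\xi+pb,\,b-xq\xi)$, and hence to $f_R$ for $R=\{(q\xi,b)\mid f_0\xi+pb=0\}$.
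\end{proof}

Fix a pencil. A family $T=(T_i)$ of vector spaces, one for each vertex, gives spaces $A_r(T)$, $B_r(T)$ and $R(T)$. A \emph{configuration} is such a family together with decompositions $A_r(T)=A_r^0\oplus A_r^1$ and $B_r(T)=B_r^0\oplus B_r^1$, and isomorphisms $x_r^0\colon A_r^0\to B_r^0$. We call $A_r^1$ and $B_r^1$ its \emph{open parts}. Its \emph{boundary relation} is
\[
\partial T=\{(a^1,b^1)\mid(a,b)\in R(T),\ b^0=x^0a^0\}\subseteq\bigoplus_r(A_r^1\oplus B_r^1)\otimes V.
\]

\begin{lemma}\label{lem:isolator}
Let $\sigma$ be a face containing a vertex which occurs in $A_r$ or $B_r$. There is a finite-dimensional configuration $T$ with the following properties. Its dimension vector is a solution with support $\sigma$, its only nonzero open parts are $A_r^1=B_r^1=k$, and $\partial T=L\oplus L'$ for subspaces $L,L'\subseteq V$.
\end{lemma}
We call $T$ an \emph{isolator} for $(\sigma,r)$.
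\begin{proof}
Put a space of countably infinite dimension at each vertex of $\sigma$, and zero elsewhere. For each $s$, the spaces attached to $A_s$ and $B_s$ are then both zero or both infinite-dimensional. So there is a configuration whose only open part is a line $ka_0$ in $A_r$, and another whose only open part is a line $kb_0$ in $B_r$. Their direct sum $T'$ has a boundary relation $L\oplus L'$. We approximate $T'$ by a finite-dimensional configuration.

Extend $x^0$ to isomorphisms $x_s$ by $a_0\mapsto b_0$. Let $\alpha,\beta$ be the coordinates along $a_0,b_0$, so that $\beta x_r=\alpha$. Then $\partial T'$ is the image of $f_R^{-1}(b_0\otimes V)$ under $\rho(a,b)=(\alpha a_r,\beta b_r)$. Choose finitely many elements of this preimage whose images span $\partial T'$. For each $\lambda$ in a basis of the annihilator of $\partial T'$, write $\lambda\rho=\omega f_R$ for a functional $\omega$ killing $b_0\otimes V$. The components of these elements and functionals, together with $a_0$ and $\beta$, span finite-dimensional spaces $P_s\subseteq A_s(T')$ and $\Omega_s\subseteq B_s(T')^*$.

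Choose a finite-dimensional $T\subseteq T'$ whose dimension vector is a solution with support $\sigma$. Take it so large that it contains all $P_s$ and $x_sP_s$, and that the maps $A_s(T)\to\Omega_s^*$ and $B_s(T)\to\Omega_s^*$ are surjective; the first of these is defined through $x_s$. The spaces $A_s(T)$ and $B_s(T)$ have equal dimension, so $x_s|_{P_s}$ extends to an isomorphism $\tilde x_s$ between them commuting with the two surjections.

In particular, $\tilde x_r$ maps $\Ker\alpha$ onto $\Ker\beta$, so we obtain a configuration with open parts $ka_0$ and $kb_0$. The chosen elements show that $\partial T\supseteq\partial T'$. The identities $\lambda\rho=\omega f_R$ remain true on $R(T)$ for $\tilde x$, and give the opposite inclusion.
\end{proof}

\subsection{Making an object projective}
\begin{theorem}\label{thm:refine}
Let $H$ be a frame with a weight $d$, and let $F\in\Ab(H)$. There are a frame $H_1$ with a weight $d_1$ and a functor $H\to H_1$ compatible with the weights, such that the image of $F$ in $\Ab(H_1)$ is isomorphic to an object of $H_1$.
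\end{theorem}
\begin{proof}
By the description of $\Ab(H)$, it suffices to do this for the kernel and cokernel of one morphism of $H$, and then to repeat the process. By Lemma \ref{lem:pencil} we may assume that the morphism is $f_R$. Fix an isolator for each pair $(\sigma,r)$ as in Lemma \ref{lem:isolator}.

\emph{Step 1: almost balanced vectors.}
Apply Proposition \ref{prop:shen} to the elements $d(e_i)$, with a small $\eps\le1/2$. As relations, use the pairs $(A_r,B_r)$ and the pairs formed by the positive and negative parts of the $\theta^\sigma$. We obtain
\[
d(e_i)=\sum_jt^j_iz_j,\qquad t^j\in\N^n,\quad z_j\in G^\sharp.
\]
Let $t$ be one of the $t^j$ and put $m_r=t(A_r)-t(B_r)$. The relations $\theta^\sigma$ give a constant $c\ge2$, depending only on $H$, such that
\begin{equation}\label{eq:gap}
\min_{i\in\sigma}t_i\le c\max_{i\notin\sigma}t_i\quad\text{whenever $\sigma$ is not a face}.
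\end{equation}
Here an empty maximum is zero.

Suppose $m_r\ne0$, and let $\mu$ be the largest $t_i$ for which $e_i$ occurs in $A_r\oplus B_r$. Two consecutive sets among $\{i\mid t_i\ge\mu c^{-l}\}$, for $0\le l\le n$, coincide. By \eqref{eq:gap} this set $\sigma_r$ is a face. Moreover $|m_r|\le\eps\,t(A_r+B_r)$, which is at most a constant times $\eps\mu$. Hence, if $\eps$ was chosen small enough, a family $T$ with dimension vector $t$ decomposes as the direct sum of a family $T^0$ and, for each $r$ with $m_r\neq0$, of $3|m_r|$ copies of the isolator for $(\sigma_r,r)$.

\emph{Step 2: configurations.}
Write $m^\pm=\max(\pm m,0)$, and put $p_r=m_r^++|m_r|$ and $q_r=m_r^-+|m_r|$. In $p_r$ of the isolators for $r$, leave the line $A_r^1$ open. In the other $q_r$, leave the line $B_r^1$ open. The spaces still to be matched have dimensions $\dim A_r(T^0)+q_r$ and $\dim B_r(T^0)+p_r$. These are equal, and we choose any isomorphism between them.

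Since the boundary relation of each isolator is a direct sum, we get
\begin{equation}\label{eq:decoupled}
\partial T=\bigoplus_r\,(k^{p_r}\otimes L_r)\oplus(k^{q_r}\otimes L'_r)
\end{equation}
for suitable $L_r,L_r'\subseteq V$. Indeed, each isolator forces its open component into $L_r$ or $L'_r$, and every such value is attained with all other open components zero.

\emph{Step 3: gluing.}
We restore the index $j$. By Lemma \ref{lem:almost}, choose $y_j\ge0$ with $z_j+y_j\ge0$ and $y_j\preceq z_j/2$. Since $\sum_jm_{jr}z_j=0$, we have
\[
\sum_j(m_{jr}^+z_j+|m_{jr}|y_j)=\sum_j(m_{jr}^-z_j+|m_{jr}|y_j),
\]
and all the summands lie in $G^+$. Take a refinement matrix, and add $|m_{jr}|(z_j-y_j)\in G^\sharp$ to its $j$-th diagonal entry. The resulting matrix $(g^r_{jl})$ over $G^\sharp$ has row sums $p_{jr}z_j$ and column sums $q_{lr}z_l$.

Let $H_1$ have vertices $Z_j$ and $Y^r_{jl}$ of weights $z_j$ and $g^r_{jl}$, and isomorphisms
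\[
Z_j^{p_{jr}}\cong\bigoplus_lY^r_{jl},\qquad\bigoplus_jY^r_{jl}\cong Z_l^{q_{lr}}.
\]
Send $e_i$ to $\bigoplus_jT^j_i\otimes Z_j$, where $T^j$ is the configuration built from $t^j$. Send $x_r$ to $x_r^0\oplus x_r^1$, where $x_r^1$ is the composite of the new isomorphisms. This functor is compatible with the weights.

The component $b^0-x^0a^0$ of the image of $f_R$ is constant. So this image reduces to the map $(a^1,b^1)\mapsto b^1-x^1a^1$ on $\bigoplus_j\partial T^j\otimes Z_j$. By \eqref{eq:decoupled}, the latter is isomorphic to the constant morphism
\[
\bigoplus_{r,j,l}Y^r_{jl}\otimes(L_{jr}\oplus L'_{lr}\to V).
\]
Its kernel and cokernel are objects of $H_1$.
\end{proof}

\section{Realizing Riesz groups}\label{sec:5}
In this section, we fix a countable Riesz group $G$ and build a split abelian category with Grothendieck monoid $G^+$.

\subsection{Stages}
\begin{definition}
A \emph{stage} consists of an abelian category $\cA$, a frame $H$ with a weight $d$, an exact functor $\Psi\colon\cA\to\Ab(H)$, and the following data for each face $\sigma$:
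\begin{itemize}
\item a residually finite dimension $\delta_\sigma\colon\K_0(\cA)\to\Gamma_\sigma$;
\item a finitely generated subgroup $\Lambda_\sigma$ such that $\Gamma_\sigma/\Lambda_\sigma$ is free;
\item a homomorphism $\pi_\sigma\colon\Gamma_\sigma\to\Kb(H_\sigma)$ with $\pi_\sigma\delta_\sigma F=[\Psi F]$ and $\pi_\sigma\Lambda_\sigma\subseteq\K(H_\sigma)$.
\end{itemize}
We call $F\in\cA$ \emph{$\sigma$-measured} if $\delta_\sigma F\in\Lambda_\sigma$, and we require the following.
\begin{enumerate}[label={\upshape(S\arabic*)}]
\item For faces $\tau\subseteq\sigma$, some homomorphism $\Gamma_\sigma\to\Gamma_\tau$ commutes with the dimensions and maps $\Lambda_\sigma$ into $\Lambda_\tau$.
\item For each solution $t$ with support $\sigma$, the form $t\pi_\sigma$ is interior in $C(\Lambda_\sigma)$.
\item For each prime ideal $\p$ and each $\sigma(\p)$-measured $F$, the image of $[\Psi F]$ under $d\colon\K(H_{\sigma(\p)})\to G/\p$ is $\ge0$.
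\end{enumerate}
\end{definition}

Call $F$ \emph{measured} if it is $\sigma$-measured for the largest face, hence for all faces. Its \emph{value} is $\val F=d[\Psi F]\in G$. Values are additive on short exact sequences, and they lie in $G^+$ by (S3) and Lemma \ref{lem:prime}. An \emph{extension} of a stage is another stage, together with an exact functor between the abelian categories which preserves measured objects and their values.

\begin{lemma}\label{lem:steps}
Each of the following can be achieved by passing to an extension.
\begin{enumerate}
\item For a given $F\in\cA$, the object $\Psi F$ is isomorphic to an object of $H$.
\item A given $g\in G^+$ is the value of a measured object.
\item Two given measured objects $A,B$ of equal value are isomorphic.
\item A given subobject $A\subseteq E$ is a direct summand.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Compose $\Psi$ with the functor of Theorem \ref{thm:refine}. A solution of $H_1$ with support $\sigma_1$ pulls back to a solution of $H$, whose support $\sigma$ depends only on $\sigma_1$. Attach to $\sigma_1$ the data of $\sigma$, composing $\pi_\sigma$ with $\Kb(H_\sigma)\to\Kb((H_1)_{\sigma_1})$. The face of $H_1$ at a prime pulls back to the face of $H$ at that prime, so the axioms are inherited.

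(2) Replace $\cA$ by $\cA\times\md k$. Add a vertex of weight $g$, and let $\Psi$ send $k$ to it. For faces containing this vertex, add a summand $\Z=\K_0(\md k)$ to $\Gamma_\sigma$ and to $\Lambda_\sigma$. For the other faces, let the new factor be null.

(3) By (1) we may assume that $\Psi A$ and $\Psi B$ lie in $H$. They have equal weight, so $d$ is a weight on the frame $H'$ obtained by adjoining an isomorphism $\Psi A\to\Psi B$. Its graph is a common complement $Y$. Apply Theorem \ref{thm:core} with $E=A\oplus B$, and use $\Psi_Y\colon\cA'\to\Ab(H')$.

A face $\sigma$ of $H'$ is also a face of $H$. Put $\theta=\delta_\sigma A-\delta_\sigma B\in\Lambda_\sigma$. If $t$ is a solution of $H'$ with support $\sigma$, then $t\pi_\sigma$ kills $\theta$. By (S2) and Lemma \ref{lem:cone} (2), Theorem \ref{thm:core} applies to $\Gamma_\sigma/\Z\theta$. Attach to $\sigma$ the resulting group, its subgroup $\Lambda_\sigma/\Z\theta$, and the map to $\Kb(H'_\sigma)$ given by part (3) of that theorem.

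Now (S1) follows from part (4), and (S2) from Lemma \ref{lem:cone} (2) and the extension of points. By part (1), every $\sigma$-measured object of $\cA'$ has the same dimension as a $\sigma$-measured object of $\cA$. This gives (S3). In $\cA'$ we have $A\cong E/B\cong X\cong E/A\cong B$.

(4) By (1) we may assume that $\Psi(E/A)$ is projective, so $\Psi A$ has a complement $Y$ in $\Psi E$. Proceed as in (3), with $B=A$, $H'=H$ and $\theta=0$.
\end{proof}

\subsection{Measuring an object}
The remaining step is the one in which perforation has to be controlled. We use Dickson's lemma in the following form: for $S\subseteq\N^n$ and $D\ge1$, there is a finite $S_0\subseteq S$ with $S\subseteq S_0+D\N^n$.

\begin{proposition}\label{prop:measure}
Every object $F_0$ of a stage is measured in some extension.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:steps} (1), assume $\Psi F_0\in H$. We keep $\cA$ and change the other data.

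\emph{Step 1: the new frame and dimensions.}
For a nonempty face $\tau$, let $\Lambda'_\tau$ consist of the elements of $\Gamma_\tau$ with a nonzero integer multiple in $\Lambda_\tau+\Z\delta_\tau F_0$. Then $\Lambda'_\tau/\Lambda_\tau$ is $0$ or $\Z$, and $\Gamma_\tau/\Lambda'_\tau$ is free. The maps in (S1) preserve these subgroups, and $\pi_\tau\Lambda'_\tau\subseteq\K(H_\tau)$ by Proposition \ref{prop:frame}.

By (S2) and Lemma \ref{lem:cone} (1), after perturbing and clearing denominators, there are a solution $t^\tau$ with support $\tau$ and points $\varphi_{\tau,+},\varphi_{\tau,-}$ of $\delta_\tau$ such that
\begin{itemize}
\item both points restrict to $t^\tau\pi_\tau$ on $\Lambda_\tau$, and both are interior in $C(\Lambda'_\tau)$;
\item the kernel of $\varphi_{\tau,+}-\varphi_{\tau,-}$ on $\Lambda'_\tau$ is $\Lambda_\tau$.
\end{itemize}
Let $\Phi_{\tau,\pm}$ belong to these points. Form $H'$ by adding vertices $e_{\tau,\pm}$, with no new isomorphisms, and put
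\[
\Psi'F=\Psi F\oplus\bigoplus_{\tau,\pm}\Phi_{\tau,\pm}F\otimes e_{\tau,\pm}.
\]
A face of $H'$ has the form $\sigma\cup J$, where $\sigma$ is a face of $H$ and $J$ is a set of new vertices. Attach to it the groups
\[
\Kb(H_\sigma)\times\prod_{(\tau,\pm)\in J}\Gamma_\tau\ \supseteq\ \K(H_\sigma)\times\prod_{(\tau,\pm)\in J}\Lambda'_\tau,
\]
the dimension $([\Psi-],(\delta_\tau))$, and the map to $\Kb(H'_{\sigma\cup J})$ which is $\varphi_{\tau,\pm}(-)[e_{\tau,\pm}]$ on the new factors. Then (S1) and (S2) hold, using Proposition \ref{prop:frame}, and $F_0$ is measured. It remains to find a weight which satisfies (S3) and preserves the old values.

\emph{Step 2: the form of the weight.}
Choose $\eta>0$ with $12\eta\sum_\tau t^\tau_i\le1$ for all $i$. We consider weights
\[
d'(e_i)=d(e_i)-6\sum_\tau t_i^\tau y_\tau,\qquad d'(e_{\tau,\pm})=3y_\tau\pm v_\tau,
\]
where $y_\tau\in G^+$ and $y_\tau\preceq\eta d(e_i)$ for $i\in\tau$, and where $v_\tau\in\gen{y_\tau}$ and $0\preceq v_\tau\preceq y_\tau$. By \eqref{eq:criterion}, these elements lie in $G^\sharp$ and generate the ideals $\gen{d(e_i)}$ and $\gen{y_\tau}$ respectively. So the face of $H'$ at a prime $\p$ is $\sigma(\p)\cup J$, where $\sigma(\p)$ is computed from $d$, and $J$ involves only faces $\tau\subseteq\sigma(\p)$.

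Put $I^\sigma=\sum_{i\notin\sigma}\gen{d(e_i)}$. Suppose that $F$ is $\sigma$-measured in the old stage, and let $w\in\Z^\sigma$ represent $[\Psi F]$. Then $\dim\Phi_{\tau,\pm}F=t^\tau(w)$ for $\tau\subseteq\sigma$, while $y_\tau\in I^\sigma$ for $\tau\not\subseteq\sigma$. The added terms cancel, and we get
\begin{equation}\label{eq:same}
d'[\Psi'F]=d[\Psi F]\quad\text{in }G/I^\sigma.
\end{equation}
In particular, the old values are preserved.

For a face $\sigma'$ of $H'$, let $S(\sigma')\subseteq\N^{\sigma'}$ be the monoid of vectors representing $[\Psi'F]$ for some $\sigma'$-measured $F$. By Proposition \ref{prop:frame}, each such $F$ has a representative. If (S3) holds at a prime $\p$ whose face lies in $\sigma'$, then $d'\ge0$ on $S(\sigma')$ modulo $\p$.

Start with all $y_\tau=v_\tau=0$, and treat the nonempty faces of $H$ in order of increasing size. At $\sigma$ we choose $y=y_\sigma$ and $v=v_\sigma$ so that (S3) holds at all primes with $\sigma(\p)=\sigma$. These elements vanish modulo each prime with $\sigma\not\subseteq\sigma(\p)$, so earlier steps are not disturbed. Primes with $\sigma(\p)=\emptyset$ impose no condition.

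\emph{Step 3: the choice of $y$.}
Let $J$ be a set of new vertices attached to faces $\tau\subsetneq\sigma$. Let $I_J$ be the ideal generated by the current weights of the vertices outside $\sigma\cup J$. For $i\in\sigma$, every prime containing $I_J+\gen{d(e_i)}$ has already been treated. So Lemma \ref{lem:prime} gives, for each $w\in S(\sigma\cup J)$, an element $0\le u\in I_J$ with
\[
d'(w)+u\ge0\pmod{\gen{d(e_i)}}\quad\text{for all }i\in\sigma.
\]
Also $0\preceq d'(w)+u$. For any $\eps>0$, Lemma \ref{lem:almost} now gives $y_w\ge0$ with $d'(w)+u+y_w\ge0$ and $y_w\preceq\eps d(e_i)$ for all $i\in\sigma$.

Take $D$ such that $D$ times each current weight lies in $G^+$, and apply Dickson's lemma to each $S(\sigma\cup J)$. Let $y$ be the sum of the $y_w$ over the resulting finitely many pairs $(J,w)$, with $\eps$ so small that $y\preceq\eta d(e_i)$ for $i\in\sigma$. Then $d'\ge0$ on $S(\sigma\cup J)$ modulo $I_J+\gen y$, for every $J$. Thus (S3) holds at all primes $\p\ni y$ with $\sigma(\p)=\sigma$. This remains true when the weights are changed by elements of $\gen y$.

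\emph{Step 4: the choice of $v$.}
Update $d'$ using this $y$ and $v=0$. Let $\sigma'$ consist of $\sigma$ and all new vertices attached to faces $\tau\subseteq\sigma$. Put $S=S(\sigma')$, $I=I^\sigma$ and $m(w)=w_{\sigma,+}-w_{\sigma,-}$. For $w\in S$ we have
\begin{equation}\label{eq:three}
3|m(w)|y\preceq d'(w),\qquad d'(w)\ge0\bmod(I+\gen y),\qquad m(w)=0\Rightarrow d'(w)\ge0\bmod I.
\end{equation}
The first statement holds because $d'(e_{\sigma,\pm})=3y$. The second follows from Step 3 and Lemma \ref{lem:prime}. For the third, let $w$ represent $[\Psi'F]$ with $F$ a $\sigma'$-measured object. Then $m(w)=0$ means $\delta_\sigma F\in\Lambda_\sigma$, so we can use \eqref{eq:same} and (S3) for the old stage.

By Dickson's lemma, there is $c\in\N$ with $d'(w)+cy\ge0\bmod I$ for all $w\in S$. Take $D\ge c$ such that $D$ times each weight lies in $G^+$. The monoid $S'=S+D\N^{\sigma'}$ is finitely generated, and we claim that \eqref{eq:three} holds on it. Only the third statement needs comment. Consider $w+Dw'$ with $w\in S$. If $w'_{\sigma,+}=w'_{\sigma,-}=0$, we are reduced to $w$. Otherwise $d'(Dw')\ge3Dy\ge cy$.

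Choose generators $w_1,\dots,w_r$ of $S'$, and put $a_j=d'(w_j)+u$ and $m_j=m(w_j)$, where $0\le u\in I$. The solutions of $\sum n_jm_j=0$ in $\N^r$ form a finitely generated monoid. Hence the hypotheses of Proposition \ref{prop:correct} hold when $u$ is large enough. We obtain $v\in\gen y$ with $0\preceq v\preceq y$ and
\[
d'(w)+m(w)v\ge0\pmod I\quad\text{for all }w\in S.
\]
The left side is the weight of $w$ once we set $v_\sigma=v$.

Finally, let $\sigma(\p)=\sigma$ and $y\notin\p$. An object $F$ which is measured for the face of $H'$ at $\p$ satisfies $\delta_\sigma F\in\Lambda'_\sigma$, so it is $\sigma'$-measured. Since $I\subseteq\p$, (S3) holds at $\p$. This completes the induction.
\end{proof}

\subsection{Passing to the limit}
\begin{theorem}\label{thm:main}
The following are equivalent for a countable cancellative monoid $M$.
\begin{enumerate}
\item $M$ is a reduced refinement monoid.
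\item $M\cong\M(\cA)$ for a skeletally small abelian category $\cA$, not necessarily linear.
\item $M\cong\M(\cA)$ for a countable $k$-linear split abelian category $\cA$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{prop:necessary}, only (1) $\Rightarrow$ (3) remains. Write $M=G^+$ for a Riesz group $G$, and start from the zero stage. Each stage has countably many objects and morphisms. So a diagonal enumeration, using Lemma \ref{lem:steps} and Proposition \ref{prop:measure}, gives a chain of extensions $\cA_0\to\cA_1\to\cdots$ such that:
\begin{itemize}
\item every object is eventually measured, and every element of $G^+$ is eventually a value;
\item any two measured objects of equal value are eventually isomorphic;
\item every monomorphism eventually splits.
\end{itemize}
The functors are exact, so the direct limit $\cA$ is abelian, and it is split. The value is an additive bijection from $\M(\cA)=\Iso\cA$ to $G^+$.
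\end{proof}

\begin{corollary}\label{cor:ring}
A countable partially ordered abelian group with order unit $(G,u)$ is isomorphic to $(\K_0(R),[R])$ for a unit-regular $k$-algebra $R$ if and only if $G$ is a Riesz group. In this case $R$ can be chosen countable.
\end{corollary}
\begin{proof}
A regular ring $R$ is unit-regular if and only if $V(R)$ is cancellative \cite[Theorem 4.5]{Go1}. So necessity follows from Proposition \ref{prop:necessary}.

Conversely, take a split $\cA$ with $\Iso\cA=G^+$. Let $U$ have class $u$, and put $R=\End(U)$. Kernels and images in $\cA$ are direct summands, so $R$ is regular. Every object is a summand of a power of $U$, so $\cA$ is equivalent to the category of finitely generated projective $R$-modules. Hence $(V(R),[R])\cong(G^+,u)$, and $R$ is unit-regular.
\end{proof}

\section{Questions}\label{sec:6}
Our argument takes place in ordered groups, and it does not solve the realization problem for non-cancellative monoids. It also leaves open the following weaker form.

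\begin{question}
Is every countable reduced refinement monoid the Grothendieck monoid of an abelian category?
\end{question}

The countability of $G$ and $k$ is used in the enumeration in Theorem \ref{thm:main}. By \cite{We2}, Corollary \ref{cor:ring} fails for groups of size $\aleph_2$. Also, some countable non-cancellative monoids can be realized over countable fields but not over uncountable ones \cite[Section 4]{Ara}.

\begin{question}
Does Corollary \ref{cor:ring} hold for groups of size $\aleph_1$, or for countable groups over uncountable fields, if $R$ is allowed to be uncountable?
\end{question}

\appendix
\section{Approximation in Riesz groups}\label{app}
In this appendix, $G$ is a Riesz group. Thus $G^+$ has refinement, and whenever $a_i\le b_j$ for finitely many $a_i,b_j$, there is $c$ with $a_i\le c\le b_j$ for all $i,j$. An \emph{ideal} is a directed convex subgroup. Ideals form a distributive lattice under sum and intersection; see \cite[Chapter 2]{Go2}. We write $g\ge0\bmod I$ for $g\in G^++I$. A proper ideal $\p$ is \emph{prime} if $I\cap I'\subseteq\p$ implies $I\subseteq\p$ or $I'\subseteq\p$.

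\begin{lemma}\label{lem:prime}
If $g\ge0\bmod\p$ for all primes $\p\supseteq I$, then $g\ge0\bmod I$.
\end{lemma}
\begin{proof}
Otherwise take $\p\supseteq I$ maximal with $g\notin G^++\p$. If $I_1,I_2\not\subseteq\p$, there are $x_j\in\p+I_j$ with $0,-g\le x_j$. An interpolating element lies in $\p+(I_1\cap I_2)$, so $I_1\cap I_2\not\subseteq\p$. Thus $\p$ is prime, a contradiction.
\end{proof}

We write $\preceq$ for the order on $G\otimes\Q$ with cone $\Q_{\ge0}G^+$, and apply it also to elements of $G$. For $0\preceq x$, let $\gen x$ be the ideal generated by any element of $G^+$ which is a positive multiple of $x$ in $G\otimes\Q$. Then $0\preceq x\preceq x'$ implies $\gen x\subseteq\gen{x'}$. Put
\[
G^\sharp=\{g\in G\mid0\preceq g\text{ and }g\in\gen g\}.
\]
This is a submonoid containing $G^+$. For $0\preceq x$ and rational $\eps>0$ we have
\begin{equation}\label{eq:criterion}
g\in\gen x,\quad\eps x\preceq g\quad\Longrightarrow\quad g\in G^\sharp,\quad\gen g=\gen x.
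\end{equation}

\begin{lemma}\label{lem:almost}
Let $g\in G$ and $0\preceq x_1,\dots,x_r$. Suppose that $g\ge0\bmod\gen{x_i}$ and $0\preceq g+x_i$ for all $i$. Then there is $y\ge0$ with $g+y\ge0$ and $y\preceq2x_i$ for all $i$.
\end{lemma}
\begin{proof}
By interpolation we may assume $r=1$. Choose integers $q,c\ge1$ and $s\in G^+$ such that $s=qx_1$ in $G\otimes\Q$, $-qg\le s$ and $-g\le cs$. Put $N=q^2c$. Division by $q$ with remainder shows that $-jg\le2qcs$ for $0\le j\le N$. In other words, every sum of $N$ elements of $\{0,-g\}$ is at most $2qcs$.

Interpolating in one summand at a time, we get $y_1,\dots,y_N\ge0,-g$ with $\sum y_j\le2qcs$. Choose $y$ with $0,-g\le y\le y_1,\dots,y_N$. Then $Ny\le2qcs$.
\end{proof}

Part (2) of the next lemma is a variant of \cite[Lemma 5.1]{Par}, and the decomposition in the proof of (3) is as in \cite[Lemma 1.9]{We1}.

\begin{lemma}\label{lem:basic}
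The following hold.
\begin{enumerate}
\item If $a,y\ge0$, $m\in\N$ and $my\preceq a$, there is $0\le e\le y$ with $\gen e=\gen y$ and $me\le a$.
\item If $e\ge0$ and $0\le b\in\gen e$, there is $w\ge0$ with $0\le2w-b\le e$.
\item If $\rho\in G^\sharp$ and $\rho\preceq x_1+\dots+x_r$ with $0\preceq x_i$, then $\rho=\sum\rho_i$ with $\rho_i\in G^\sharp$ and $\rho_i\preceq2rx_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that we have such an $e$ with $je\le a$ for some $j<m$. Then $e\preceq a-je$, so $e$ is a finite sum of elements of $[0,a-je]$. Choose $e'$ above these summands and below both $e$ and $a-je$. Then $\gen{e'}=\gen e$ and $(j+1)e'\le a$.

(2) The element $b$ is a sum of elements of $[0,e]$, and we add them one at a time. Suppose $2w=b+\rho$ with $\rho\in[0,e]$, and let $b'\in[0,e]$. Choose $z$ with $0,\rho+b'-e\le z\le\rho,b'$. Then $2(w+b'-z)-(b+b')=\rho+b'-2z\in[0,e]$.

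(3) First let $\rho\ge0$. Choose $n\ge1$ and $b_i\in G^+$ with $b_i=nx_i$ in $G\otimes\Q$ and $n\rho\le\sum b_i$. Split each of the $n$ copies of $\rho$ into $r$ parts, so that the $i$-th parts add up to at most $b_i$. A common refinement gives $\rho=\sum_\nu\rho_\nu$, indexed by the maps $\nu\colon\{1,\dots,n\}\to\{1,\dots,r\}$, with $\sum_\nu|\nu^{-1}(i)|\rho_\nu\le b_i$. Assign each $\nu$ to an $i$ with $|\nu^{-1}(i)|\ge n/r$. This yields $\rho_i\ge0$ with $\rho_i\preceq rx_i$.

In general, Lemma \ref{lem:almost} gives $y\ge0$ with $\rho+y\ge0$ and $y\preceq\rho/(2r)$. By the first case, $\rho+y=\sum p_i$ with $0\le p_i\preceq2rx_i$, and then $y=\sum y_i$ with $0\le y_i\preceq p_i/2$. Take $\rho_i=p_i-y_i$.
\end{proof}

\begin{proposition}\label{prop:shen}
Let $a=(a_i)\in(G^\sharp)^n$ and $\eps>0$. Suppose that we are given finitely many pairs $\alpha,\beta\in\N^n$ with $\sum\alpha_ia_i=\sum\beta_ia_i$. Then $a=\sum_jt^jz_j$ for finitely many $t^j\in\N^n$ and $z_j\in G^\sharp$ such that
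\[
|t^j(\alpha)-t^j(\beta)|\le\eps\,t^j(\alpha+\beta)\quad\text{for all $j$ and all the given pairs}.
\]
\end{proposition}
\begin{proof}
The required inequality is preserved by sums of vectors $t$. So we may treat one pair at a time, applying the result again to the family $(z_j)$. We may also set aside the indices with $\alpha_i=\beta_i=0$. Put $\theta=\alpha-\beta$ and $s=\sum a_i$; we may assume $s\ne0$.

\emph{Claim.} There are a finite set $T\subseteq\N^n$ of nonzero vectors with $t(\theta)=0$, and a constant $c$, both depending only on $\theta$, with the following property. If $0\preceq x$, $0\le p_i\in\gen x$ and $-x\preceq\sum\theta_ip_i\preceq x$, then $p=\sum_{t\in T}tz_t+\rho$ with $z_t\ge0$ and $0\le\rho_i\preceq cx$.

This is trivial for $\theta=0$. We use induction on $\max|\theta_i|$, and then on the number of indices attaining it. By symmetry let $\theta_1=\max|\theta_i|$, and let $j$ range over the indices with $\theta_j<0$. Then $p_1\preceq x+\sum p_j$. Lemma \ref{lem:almost} and refinement give $p_1=\rho_1+\sum q_j$ with $0\le\rho_1\preceq2x$ and $0\le q_j\le p_j$. Remove $p_1$, replace $p_j$ by $p_j-q_j$, and add the elements $q_j$ with coefficients $\theta_1+\theta_j$. Here $q_j$ is attached to the sum of the first and $j$-th basis vectors. The induction hypothesis applies to this family, with $(1+2\theta_1)x$ in place of $x$. The claim follows.

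Now let $\eta>0$ be small. By Lemma \ref{lem:almost}, choose $y_i\ge0$ with $a_i+y_i\ge0$ and $y_i\preceq\eta a_i/2$. By the same lemma, choose $y'_i\ge0$ such that $p_i=a_i-2y_i+y'_i\ge0$ and $y'_i\preceq y_i$. Then $a_i-p_i\in G^\sharp$ and $a_i-p_i\preceq\eta s$. Applying the claim to $p$, we get
\[
a=\sum_{t\in T}tz_t+\rho,\qquad z_t\ge0,\quad\rho_i\in G^\sharp,\quad\rho_i\preceq c_1\eta s.
\]
Here and below, the $c_l$ depend only on $\theta$. For small $\eta$ it follows that $s\preceq c_2\sum z_t$. So Lemma \ref{lem:basic} (3) gives $\rho_i=\sum_t\rho_{it}$ with $\rho_{it}\in G^\sharp$ and $\rho_{it}\preceq c_3\eta z_t$.

Fix an integer $N\ge\max|\theta_i|/\eps$, and let $\mathbf e_i$ be the $i$-th basis vector. Then
\[
a=\sum_tt\Bigl(z_t-N\sum_i\rho_{it}\Bigr)+\sum_{i,t}(Nt+\mathbf e_i)\rho_{it}.
\]
For small $\eta$, all the coefficients lie in $G^\sharp$ by \eqref{eq:criterion}. The vectors $t$ and $Nt+\mathbf e_i$ satisfy the required inequality.
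\end{proof}

\begin{proposition}\label{prop:correct}
Let $y\in G^+$, $a_1,\dots,a_r\in G$ and $m_1,\dots,m_r\in\Z$. Suppose that $3|m_j|y\preceq a_j$ and $a_j\ge0\bmod\gen y$ for all $j$. Suppose also that $\sum n_ja_j\ge0$ whenever $n_j\in\N$ and $\sum n_jm_j=0$. Then there is $v\in\gen y$ with $0\preceq v\preceq y$ and $a_j+m_jv\ge0$ for all $j$.
\end{proposition}
\begin{proof}
Extend $a$ and $m$ additively to $\N^r$. Let $P(n)$ be the statement that some $v\in\gen y$ with $0\preceq v\preceq y$ satisfies
\[
a(\gamma)+\frac{m(\gamma)}n\,v\ge0\quad\text{for all $\gamma\in\N^r$ with $n\mid m(\gamma)$}.
\]
We must prove $P(1)$.

There is $c\ge1$ such that $ca_j\ge y$ and $a_j\ge-cy$ whenever $m_j\ne0$, while $a_j\ge0$ if $m_j=0$. Hence $a(\gamma)\ge0$ as soon as $|m(\gamma)|$ is large. So $P(n)$ holds with $v=0$ for all large $n$, and it suffices to show that $P(2n)$ implies $P(n)$.

Let $v_0$ witness $P(2n)$. Put $\kappa=m/n$ on the monoid of those $\gamma$ with $n\mid m(\gamma)$, and fix a finite generating set of this monoid. Call $\gamma$ even or odd according to the parity of $\kappa(\gamma)$. For even $\gamma$, we have $b(\gamma)=a(\gamma)+\frac{\kappa(\gamma)}2v_0\ge0$. Repeated use of Lemma \ref{lem:basic} (1) gives $0\le e\le y$ with $\gen e=\gen y$ such that
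\begin{align*}
|\kappa(\gamma)|e&\le b(\gamma)&&\text{for even generators }\gamma,\\
(|\kappa(\gamma)|+|\kappa(\gamma')|)e&\le b(\gamma+\gamma')&&\text{for odd generators }\gamma,\gamma'.
\end{align*}
Indeed, these inequalities hold for $\preceq$ with $y$ in place of $e$.

For an odd generator put $x_\gamma=|\kappa(\gamma)|e-a(\gamma)-\frac{\kappa(\gamma)-1}2v_0$. Then $x_\gamma+x_{\gamma'}\le v_0$, and $x_\gamma\le0\bmod\gen y$. So we can add to this family an element $-cy$, with $c$ large, keeping all sums of two members at most $v_0$. Interpolate $z'$ between the members $x$ and the elements $v_0-x$. Then interpolate $z$ between the members and the pair $z',v_0-z'$. We obtain $z\ge x_\gamma$, $z\ge-cy$ and $2z\le v_0$. In particular $z\in\gen y$.

By Lemma \ref{lem:basic} (2), there is $w\ge0$ with $2w=v_0-2z+\rho$ and $0\le\rho\le e$. Put $v=z+w$. Then $v\in\gen y$ and $2v=v_0+\rho$, so $0\preceq v\preceq y$. For a generator $\gamma$ with $\kappa=\kappa(\gamma)$, we have
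\[
a(\gamma)+\kappa v=
\begin{cases}
b(\gamma)+\frac\kappa2\rho&\text{if $\kappa$ is even},\\[2pt]
(v-x_\gamma)+|\kappa|e+\frac{\kappa-1}2\rho&\text{if $\kappa$ is odd}.
\end{cases}
\]
Both expressions are $\ge0$. This proves $P(n)$.
\end{proof}

\end{document}
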